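\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\HH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Mordell--Weil ranks over non-abelian extensions]{Hodge--Tate forms and the Mordell--Weil rank of elliptic curves over non-abelian extensions of function fields}
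\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix a non-isotrivial elliptic curve over the function field of a curve in characteristic zero, and fix a branch locus. We prove that for all large primes $p$ the Mordell--Weil rank is bounded over all Galois covers whose group is a $p$-group of bounded Pr\"ufer rank. In particular the Mordell--Weil group is finitely generated in every pro-$p$ $p$-adic Lie tower. For every prime $p$ we obtain a power saving over P\'al's bound in a wide class of $p$-adic Lie towers.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero and let $\C$ be a smooth projective geometrically irreducible curve over $k$, of genus $g$ and with function field $F$. Fix a non-isotrivial elliptic curve $E$ over $F$ and a finite set $S$ of closed points of $\C$. We study the regular geometrically Galois covers $\C'\to\C$ which are unramified outside $S$. Write $F'$ for the function field of such a cover and $G$ for its geometric Galois group. The group $E(F')$ is finitely generated by the Lang--N\'eron theorem. When $S$ avoids the conductor of $E$, P\'al \cite{Pal} proved that
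\[
\rank E(F')\leq\epsilon(G,\Sigma)\big(c_E-d_E/6+2g-2+\deg(S)\big).
\]
Here $c_E$ and $d_E$ are the degrees of the conductor and the minimal discriminant, $\Sigma\subseteq\mathrm{Aut}(G)$ is the image of the absolute Galois group of $k$, and $\epsilon(G,\Sigma)$ is Ellenberg's constant. Extending $k$ cannot lower the rank, so from now on we take $k$ algebraically closed. Then $\epsilon(G,\Sigma)=|G|$, and the bound is linear in the degree of the cover.

A finite or profinite group has \emph{Pr\"ufer rank} at most $r$ if each closed subgroup is topologically generated by $r$ elements. In our main result $S$ may meet the conductor, and the bound does not grow with $|G|$.

\begin{thm}\label{main}
There is a $p_0$, depending only on $E$ and $S$, with the following property. For every prime $p>p_0$ and every $r$ there is a finite extension $F^\natural|F$ such that $E(F')\subseteq E(F^\natural)$ whenever $G$ is a $p$-group of Pr\"ufer rank at most $r$. In particular, for all these covers
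\[
\rank E(F')\leq B(E,S,p,r).
\]
\end{thm}

Compact $p$-adic Lie groups have finite Pr\"ufer rank, so we get the following.

\begin{cor}\label{cor}
Let $p>p_0$, and let $F_\infty|F$ be a Galois extension, unramified outside $S$, whose group is a pro-$p$ $p$-adic Lie group. Then $E(F_\infty)$ is finitely generated.
\end{cor}

Our second theorem holds for every prime, and the group need not be pro-$p$.

\begin{thm}\label{second}
Let $F_\infty|F$ be a Galois extension, unramified outside $S$, whose group $G$ is a $p$-adic Lie group of dimension $d$. Let $G_0$ be a uniform open normal subgroup, and let $F_n$ be the fixed field of $G_0^{p^n}$. Assume one of the following:
\begin{enumerate}
\item[$(i)$] the inertia group at some point of $S$ is infinite;
\item[$(ii)$] some open subgroup of $G$ maps onto $\Z_p$;
\item[$(iii)$] $F_\infty\supseteq F(A[p^\infty])$ for a non-isotrivial abelian variety $A$ over $F$.
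\end{enumerate}
Then $\rank E(F_n)=O\big([F_n:F]^{1-1/(4d)}\big)$.
\end{thm}

P\'al's bound sharpened earlier ones of Silverman \cite{Si} and Ellenberg \cite{El}, and Kloosterman \cite{Kl} gave another proof of it. Ellenberg studied $p$-adic Lie towers and asked when $E(F_\infty)$ is finitely generated \cite[Question 1]{El}. He proved this for certain $\Z_p$-towers under hypotheses on a Galois action, and Pacheco \cite{Pac} extended that result to abelian varieties. The closest work to ours is by Dolce and Tropeano \cite{DT}. They prove that $E$ has a finitely generated group of points over the maximal \emph{abelian} extension unramified outside $S$. They also construct an $E$ whose rank is unbounded in a tower of Galois covers of $2$-power degree with fixed branch locus, so boundedness requires some restriction on $G$. Corollary \ref{cor} answers Ellenberg's question for all pro-$p$ Lie towers with $p>p_0$. These include the towers with semisimple Lie algebra, where no open subgroup has an infinite abelian quotient.

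We do not prove that the rank is bounded in every $p$-adic Lie tower for every $p$. Nor do we prove that $\rank E(F')=o(|G|)$ for arbitrary $G$. The constant $B$ is not made explicit.

Where P\'al uses complex Hodge theory and Dolce and Tropeano use Frobenius at primes not dividing $|G|$, we work at the prime $p$ itself. A cyclic cover of degree $p^j$ carries a differential form $\theta$, which measures its wild ramification on the $p$-adic analytic curve. Where $\theta$ is not too small, a fixed multiple of each new section of $E$ lies in the formal group. Its logarithm is a bounded section of the inverse of the Hodge bundle. This line bundle has negative degree, so the maximum principle makes the logarithm very small, and the section becomes locally divisible by $p$. For large $p$ local divisibility implies global divisibility, which forces the section to be torsion.

Several ingredients are known in other forms. The form $\theta$ is the Hodge--Tate differential as described by Coleman \cite{Col}. The form $\Theta$ of Section 4 is an elementary counterpart of the geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. Lemma \ref{sen} is a variant of Sen's ramification theorem \cite{Sen}; compare \cite{Oh,He}. The determinant arguments in Lemma \ref{wild} and Proposition \ref{span} are of a classical kind; compare \cite{KL}. The use of Iwasawa modules in this problem goes back to \cite{El}.

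\begin{cont}
Section 2 introduces the forms $\theta$, and Section 3 proves the local divisibility of sections over cyclic covers. In Section 4 we follow $\theta$ up a non-abelian tower. Theorem \ref{second} is proved in Section 5, and Theorem \ref{main} in Section 6.
\end{cont}

\section{Hodge--Tate forms on covers}

\begin{notn}
Both theorems allow us to enlarge $S$ and to replace $F$ by a fixed finite extension. So we assume that $E[15]\subset E(F)$ and that $S$ contains the places of bad reduction. Put $U=\C-S$ and $\Gamma=\pi_1(U)$, a free profinite group of finite rank. A \emph{cover} is a connected finite cover $Y\to\C$ which is \'etale over $U$, and $Y^\circ$ is the preimage of $U$.

We may also assume that $k=\overline\Q$. Indeed, spread out $(\C,S,E)$, and $A$ in case $(iii)$, over a variety over $\overline\Q$. Choose a closed fibre in which $E$ and $A$ stay non-isotrivial. Specialisation preserves $\Gamma$, its inertia subgroups and the Tate modules. On each cover it gives an equivariant map of Mordell--Weil groups. This map is injective, because it respects the Kummer embeddings $E(F')/n\hookrightarrow H^1(Y^\circ,E[n])$ and $E(F')$ is finitely generated. By the Lang--N\'eron theorem, extending an algebraically closed field of constants does not change $E(F')$.
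\end{notn}

\begin{notn}
Let $\kappa$ be an uncountable algebraically closed field of characteristic $p$. Let $K$ be the completed algebraic closure of $K_0=W(\kappa)[1/p]$, with $|p|=1/p$. Fix an isomorphism $\Z_p(1)\cong\Z_p$. An embedding $\iota:\overline\Q\to K$ turns each cover $Y$ into a Berkovich curve $Y^\an$ over $K$. We write $\HH(y)$ for the completed residue field at $y$. We use semistable reduction and the Poincar\'e--Lelong formula freely; see \cite{BPR}.

Choose $N\in\{3,5\}$ prime to $p$. Then $E$ defines a non-constant map from $\C$ to the modular curve $X(N)$. The latter has a smooth model of genus zero on which the cusps are disjoint. Let $\omega$ be the Hodge bundle of $E$, with the metric coming from this model. Give $\Omega=\Omega^1_{\C}(\log S)$ any model metric. Both bundles have positive degree. We keep the same names for their pull-backs to covers; the pull-back of $\Omega$ is the logarithmic cotangent bundle.

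If a point $Q$ of $E$ lies in the formal group, let $|Q|$ be the absolute value of its formal parameter. Otherwise put $|Q|=1$. Since $|pQ|\leq\max(|p||Q|,|Q|^p)$, we have
\begin{equation}\label{formal}
|Q|\leq|p|^{1/(2p-2)}\quad\Longrightarrow\quad|p^2Q|\leq|p|^{3/2}.
\end{equation}
The logarithm is an isometric isomorphism from the group $|Q|\leq|p|^{3/2}$ onto the corresponding ball in $\omega^{-1}$.
\end{notn}

\begin{defn}
Cover $\C^\an$ by finitely many affinoids with \'etale coordinates $t$, such that those meeting $S$ are discs in which $S$ is given by $t=0$. Apply the inverse function theorem, with a uniform radius, to $t-t(x)$, or to $t/t(x)-1$ on these discs. We obtain a constant $\lambda\geq1$ and, for each $x\in U(K)$, a closed disc $\Delta_x=\{|z|\leq1\}\subset U^\an$ centred at $x$ on which $\lambda^{-1}\leq\|dz\|\leq\lambda$.

For $\rho\in p^{\Q}$ with $\rho\leq1$, a cover is \emph{$\rho$-split} if it splits over the subdisc $|z|\leq\rho$ of every $\Delta_x$. Every cover is $\rho$-split for some $\rho$. This follows from the same theorem, because near $S$ a cover is given by a root of $t$.
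\end{defn}

\begin{lemma}\label{theta}
For every cover $Y$ there is a $\Z_p$-linear map
\[
\theta:H^1(Y^\circ,\Z_p)\longrightarrow H^0(Y_K,\Omega),
\]
compatible with pull-back, with the following property. Let $\Delta=\{|z|\leq1\}$ be a closed disc in $(Y^\circ)^\an$, and let the unit $u$ on $\Delta$ have Kummer class $a\bmod p^j$. Then $\theta(a)-du/u\in p^j\mathcal O_K\langle z\rangle dz$.
\end{lemma}

\begin{proof}
Since $H^1(Y,\Omega)=0$, for $y\in Y^\circ(K)$ there is a $\tau_y\in H^0(Y_K,\Omega(y))$ with residue $1$ at $y$. We may choose it algebraically in $y$, locally on $Y$. Using a finite affinoid cover of $Y^\an$, we arrange that at each fixed point of type 2 the norm of $\tau_y$ is bounded independently of $y$.

Choose rational functions $u_j$ with Kummer class $a\bmod p^j$. Their orders on $Y^\circ$ are divisible by $p^j$. Put
\[
\theta_j=du_j/u_j-\sum_{y\in Y^\circ(K)}\mathrm{ord}_y(u_j)\,\tau_y\in H^0(Y_K,\Omega).
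\]
Let $x$ be the Gauss point of $\Delta$. At $x$ the difference $\theta_j-du_j/u_j$ tends to zero. Every $h\in\HH(x)^*$ satisfies $|h^{-1}dh/dz|\leq1$, and $u_{j+1}/u_j$ is a $p^j$-th power. So $\theta_j$ is a Cauchy sequence in a finite dimensional space. Its limit $\theta(a)$ equals $\lim du_j/u_j$ at the Gauss point of every disc, which gives linearity and functoriality. The last claim holds because $u/u_j$ is a $p^j$-th power in $\HH(x)$.
\end{proof}

\begin{lemma}\label{split}
Let $Y$ be $\rho$-split, let $a\in H^1(Y^\circ,\Z_p)$, and let $Y_l\to Y$ be the cyclic cover defined by $a\bmod p^l$. Then $\|\theta(a)\|\leq\lambda/\rho$ everywhere. If $\|\theta(a)\|\leq B$ everywhere, then:
\begin{enumerate}
\item[$(i)$] $Y_l$ is $\rho'$-split if $\rho'\leq\rho/p$ and $\lambda B\rho'\leq p^{-l-2}$;
\item[$(ii)$] $Y_l$ is $p^{-\varepsilon}\rho$-split if $\varepsilon\in\Q_{>0}$ and $\lambda B\rho\leq\varepsilon p^{-l-2}$.
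\end{enumerate}
\end{lemma}

\begin{proof}
Work on one sheet over a disc of radius $\rho$, with its coordinate rescaled to $|z|\leq1$. Represent $a$ modulo a high power of $p$ by a unit $u$ with $u(0)=1$. Lemma \ref{theta} gives the first claim. It also shows that $\log u=\sum b_iz^i$ with $|b_i|\leq i\lambda B\rho$. On $|z|\leq t$ we get $|\log u|\leq\lambda B\rho t$ if $t\leq1/p$, and $|\log u|\leq\lambda B\rho/\varepsilon$ if $t=p^{-\varepsilon}$. On a disc where $|\log u|\leq p^{-l-2}$, the unit $u$ is the $p^l$-th power of $\exp(p^{-l}\log u)$.
\end{proof}

\section{Sections over deeply ramified cyclic covers}

\begin{notn}\label{cyc}
Let $Y$ be a $\rho$-split cover and let $a\in H^1(Y^\circ,\Z_p)$ be non-zero modulo $p$. Let $Y_j\to Y$ be the cyclic cover defined by $a\bmod p^j$. Identify its group with $\mu_{p^j}$, and let $\gamma$ be an element of order $p$. Put
\[
M(a,j)=\{P\in E(K(Y_j)):(1+\gamma+\dots+\gamma^{p-1})P=0\}.
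\]
This is a finitely generated $\Z[\zeta_{p^j}]$-module. Fix an integer $e$ with $1\leq e<j$, and set
\[
\beta=\rho\|\theta(a)\|,\qquad\eta=\lambda p^{(e-j)/2},\qquad\mathcal W=\{y\in Y_j^\an:\beta(y)>\eta\}.
\]
\end{notn}

\begin{prop}\label{key}
There is a constant $b>1$, independent of $Y,\rho,a,j$ and $e$, such that the following holds for all $P\in M(a,j)$.
\begin{enumerate}
\item[$(i)$] We have $|p^3P|\leq|p|^{3/2}$ on $\mathcal W$. Thus $f=\log(p^3P)$ is an analytic section of $\omega^{-1}$ on $\mathcal W$.
\end{enumerate}
Suppose also that $s\geq0$, and that $P\in p^sE(\HH(y'))$ for every point $y'\in Y_j^\an$ of type 2 fixed by $\mu_{p^{e+1}}$. Then:
\begin{enumerate}
\item[$(ii)$] $\|f\|\leq p^{-s}$ on $\mathcal W$;
\item[$(iii)$] $p^3P\in p^{s+8}E(\HH(y))$ for every point $y$ of type 2 with $\beta(y)\geq b\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to check $(i)$ and $(ii)$ on the dense set of points $y\in\mathcal W\cap Y_j^\circ(K)$. We first find a good disc around such a point. Take the sheet of $Y$ of radius $\rho$ centred at the image of $y$, with its coordinate rescaled to $|z|\leq1$. Over it $Y_j$ has an equation
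\[
w^{p^j}=u=1+b_1z+b_2z^2+\cdots,\qquad|b_i|<1,\qquad w(y)=1.
\]
By Lemma \ref{theta} we have $|b_1|>p^{(e-j)/2}$. Hence $t=p^{e-j}/|b_1|$ is less than $|b_1|$, and $u$ maps the disc $|z|\leq t$ isomorphically onto the disc $|u-1|\leq p^{e-j}$. Put $R=|p|^{1/p^{e+1}}$. On $|w-1|\leq R$ the maximum of $|w^{p^j}-1|$ is
\[
\max_{0\leq i\leq j}p^{i-j}R^{p^i}=p^{e-j}.
\]
So the component through $y$ of the preimage of $|z|\leq t$ is the closed disc $\Delta'=\{|w-1|\leq R\}$. It is stable under $\mu_{p^{e+1}}$. Let $y'$ be its Gauss point. On $\mathcal O(\Delta')$ and on $\HH(y')$ the operator $\gamma-1$ has norm at most $|\zeta_p-1|/R\leq|p|^{1/(2p-2)}$.

We claim that every point $Q$ of $E$ over $\Delta'$, or over $\HH(y')$, satisfies
\begin{equation}\label{schwarz}
|\gamma Q-Q|\leq|p|^{1/(2p-2)}.
\end{equation}
The image of $\Delta'$ in $X(N)$ is a closed disc missing the cusps, so it lies in one residue class. If this is the class of a cusp, then $E$ is a Tate curve over $\Delta'$. Then $Q$ lifts to a unit $v$, and $|\gamma v/v-1|\leq|p|^{1/(2p-2)}$. Otherwise $E$ has good reduction with constant special fibre. The special fibre of a semistable model of $\Delta'$ is a connected union of rational curves. So a section over $\Delta'$ has constant reduction, and is therefore integral. A point over $\HH(y')$ is integral by properness. In both situations $\gamma Q$ is congruent to $Q$ to the stated precision. This proves the claim.

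Choose $\alpha\in\Z[\gamma]$ with $(\gamma-1)\alpha=p$ on $M(a,j)$. Then $p^3P=p^2(\gamma-1)\alpha P$, and $(i)$ follows from \eqref{schwarz} and \eqref{formal}. Under the additional hypothesis, $\alpha P=p^sQ$ with $Q\in E(\HH(y'))$. Hence $f(y')=p^s\log(p^2(\gamma-1)Q)$ has norm at most $p^{-s}$. As $\omega$ has a generator of norm one on $\Delta'$, we get $\|f(y)\|\leq\|f(y')\|\leq p^{-s}$. This is $(ii)$.

Since $\omega$ is ample, there are an $n\geq1$ and finitely many sections $h_i$ on $\C$ which generate $\omega^n\otimes\Omega^{-1}$. Each $f^n\theta(a)h_i$ is an analytic function on $\mathcal W$. The compact set $Z=\{\beta\geq p\eta\}\subset\mathcal W$ is not all of $Y_j^\an$, because $\theta(a)$ has a zero. The absolute value of an analytic function is constant near a local maximum, and $Y_j^\an$ is connected. So if $Z$ is not empty, each of our functions attains its maximum over $Z$ at a point where $\beta=p\eta$. By $(ii)$,
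\[
\|f\|^n\beta\leq b'\eta\,p^{-sn}\quad\text{on }Z,
\]
where $b'$ depends only on $p$ and the $h_i$. Take $b=\max(p,b'p^{10n})$. If $\beta(y)\geq b\eta$, then $\|f(y)\|\leq p^{-s-10}$, and so $p^3P=p^{s+8}\exp(p^{-s-8}f(y))$.
\end{proof}

\section{Hodge--Tate forms in powerful towers}

\begin{notn}
In this section $G$ is a finite or infinite quotient of $\Gamma$, with a powerful open normal pro-$p$ subgroup $G_0$. Put $G_m=G_0^{p^m}$, and let $\C_m$ be the corresponding cover. Recall from \cite[Chapters 1--3]{DDMS} that $G_{m+1}$ is the set of $p$-th powers of elements of $G_m$, and that $G_m/G_{2m+1}$ is abelian.

A character $\chi:G_m\to\Z/p^j$ lifts to a class $a\in H^1(\C_m^\circ,\Z_p)$, because $\pi_1(\C_m^\circ)$ is free. Choose a lift and put $\Theta(\chi)=p^m\theta(a)$. For $j\leq l\leq m$ define $\chi_l:G_l\to\Z/p^j$ by $\chi_l(x)=\chi(x^{p^{m-l}})$. By descending induction $\chi_l$ is a character, since $G_l/G_{l+1+j}$ is abelian. It has the same image as $\chi$, and $\chi_l|_{G_{l+1}}=p\chi_{l+1}$. Finally, fix an integer $j_0$ with $\lambda^2p^{1-j_0}\leq p^{-2}$.
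\end{notn}

\begin{lemma}\label{chain}
There is an integer $c\geq0$, depending only on $\iota$ and on the covers $\C_0,\dots,\C_{2j_0}$, such that every $\C_m$ is $p^{-m-c}$-split. For $\chi:G_m\to\Z/p^j$ and $j\leq l\leq m$ we have, for any choice of lifts,
\begin{equation}\label{compare}
\|\Theta(\chi)-\Theta(\chi_l)\|\leq\lambda p^{c+1-j}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\C_l$ is $p^{-l-c}$-split for all $l\leq m$. Let $a_l$ lift $\chi_l$. On $\C_{l+1}$ the class $a_l-pa_{l+1}$ is divisible by $p^j$, and so is the difference of two lifts of one character. Thus Lemma \ref{split} and the ultrametric inequality give \eqref{compare} for characters of $G_m$.

Choose $c$ so that the splitting claim holds for $m<2j_0$, and so that $\lambda\|\Theta(\psi)\|\leq p^{c-2}$ for one lift of each $\psi:G_{j_0}\to\Z/p^{j_0}$. Let $m\geq j_0$ and assume the claim up to $m$. By \eqref{compare}, every $\chi:G_m\to\Z/p^{j_0}$ satisfies $\lambda\|\Theta(\chi)\|\leq p^{c-2}$. By Lemma \ref{split}$(i)$ its cyclic cover is $p^{-m-j_0-c}$-split. The compositum of these covers is $\C_{m+j_0}$, so the claim follows by induction.
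\end{proof}

\begin{defn}
Suppose now that $G_0$ is uniform, with Lie lattice $\g$, and put $\g^*=\Hom(\g,\Z_p)$. For $j\leq m$ the map $x\mapsto p^{-m}\log x$ identifies $G_m/G_{m+j}$ with $\g/p^j\g$. Lift $G_m\to\g/p^m\g$ to a class $a_m\in H^1(\C_m^\circ,\g)$, and put
\[
\Theta_m=p^m\theta(a_m)\in\g\otimes H^0(\C_{m,K},\Omega).
\]
We use the maximum norm with respect to a basis of $\g$. The class $a_m-pa_{m+1}$ is divisible by $p^m$. Hence, if $\C_{m+1}$ is $\rho$-split,
\begin{equation}\label{cauchy}
\|\Theta_m-\Theta_{m+1}\|\leq\lambda p^{-2m}/\rho.
\end{equation}
So $\Theta_m$ converges uniformly on $\varprojlim\C_m^\an$ to a limit $\Theta=\Theta_\iota$, and $\|\Theta-\Theta_m\|\leq\lambda p^{c+1-m}$. The class $a_m$ is equivariant modulo $p^m$ for the adjoint action of $G$, so $\Theta$ is equivariant. The construction is compatible with passing to the quotient of $\g$ by a saturated $G$-stable ideal.
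\end{defn}

\begin{lemma}\label{zero}
If $\Theta$ vanishes at a point lying above a point $x\in\C^\an$ of type 2, then there is a $\rho$ such that all the $\C_m$ are $\rho$-split.
\end{lemma}

\begin{proof}
By equivariance, $\|\Theta_m\|\ll p^{-m}$ on the whole fibre over $x$. There is a constant $B$ such that $\sup\|h\|\leq B^i\|h(x)\|$ for all $i$ and all $h\in H^0(\C_K,\Omega^i)$. Indeed, by the Poincar\'e--Lelong formula $\log\|h\|$ has slopes $O(i)$ on a fixed finite graph, which contains $x$ and on which the supremum is attained. Apply this to the elementary symmetric functions of the conjugates of a coordinate of $\Theta_m$. We get $\|\Theta_m\|\ll p^{-m}$ everywhere, so $\Theta=0$ and $\|\theta(a_m)\|\ll1$.

Lemma \ref{split}$(i)$, with $l=m$, now shows that $\C_{2m}$ is split at a radius $\gg p^{-m}$. Then \eqref{cauchy} gives $\|\Theta_m\|\ll p^{-3m/2}$, that is, $\|\theta(a_m)\|\ll p^{-m/2}$. By Lemma \ref{split}$(ii)$, if $\C_m$ is $\rho$-split, then $\C_{m+1}$ is $p^{-\varepsilon_m}\rho$-split with $\varepsilon_m\ll p^{-m/2}$. The series $\sum\varepsilon_m$ converges.
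\end{proof}

\begin{lemma}\label{wild}
Under the hypotheses of Theorem \ref{second} there is an $\iota$ such that $\Theta_\iota$ does not vanish at any point lying above a point of type 2.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{zero}, for each $\iota$ the whole tower is $\rho$-split for some $\rho$. In case $(i)$ the cover $\C_m$ is given near a point of $S$ by $t^{1/e_m}$, where $|e_m|\to0$. For large $m$ this is not $\rho$-split.

In case $(ii)$ we may therefore assume that all inertia groups are finite. The $\Z_p$-quotient gives a non-zero $a\in H^1(\C_m,\Z_p)$ for some $m$, and for each $\iota$ this class vanishes on a disc. The Hodge--Tate map $H^1(X,\Q_p)\to H^0(X,\Omega^1)(-1)$ exists for every smooth rigid space $X$ and commutes with restriction \cite[Proposition 3.23]{Sch2}. So it kills $a$, for every $\iota$. Let $V$ be the span of the Galois conjugates of $a$ over a number field of definition of $\C_m$. Then $V$ has only the Hodge--Tate weight zero at every place above $p$. Hence $\det V$ has finite order, which contradicts the Riemann hypothesis for curves.

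In case $(iii)$ the Tate module of $A$ is constant on a disc over $K$. The $p$-adic Simpson functor \cite[Theorem 2.1]{LZ} is local, and the Higgs bundle it attaches to a local system is computed over $K$. By the de Rham comparison theorem \cite[Theorem 1.10]{Sch1}, for this Tate module it gives the associated graded of the Gauss--Manin connection. So the Kodaira--Spencer map of $A$ vanishes on a disc, and $A$ is isotrivial. This is a contradiction.
\end{proof}

\section{Rank bounds for every prime}

\begin{notn}
Let $F_\infty$ be as in Theorem \ref{second}, and fix $\iota$ as in Lemma \ref{wild}. Let $T$ be the $p$-adic Tate module of $E$, and let $\mathcal N$ be the kernel of $\Gamma\to G\times\mathrm{GL}(T)$. Each $P\in E(F_\infty)$ has a Kummer homomorphism $\xi_P:\mathcal N\to T$. Call $\sigma\in\mathcal N$ \emph{local} if it lies in a decomposition group of a point of $\C^\an$ of type 2. Put
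\[
\nu(P)=\sup\{|\xi_P(\sigma)|:\sigma\text{ local}\}.
\]
This is a $G$-invariant seminorm. Both $\xi_P$ and $\nu(P)$ make sense for $P\in E(F_\infty)\otimes\Z_p$.
\end{notn}

\begin{lemma}\label{noeth}
There are local elements $\sigma_1,\dots,\sigma_q$, with $q\geq1$, such that
\[
\nu(P)\leq\max\{|\xi_{xP}(\sigma_i)|:1\leq i\leq q,\ x\in G\}\qquad\text{for all }P.
\]
\end{lemma}

\begin{proof}
The group $X=\Hom(E(F_\infty),\Z_p)$ is a compact module over the Noetherian ring $\Z_p[[G]]$. Kummer theory embeds $E(F_\infty)/p$ in $H^1(\Gamma,C(G,E[p]))$, where $C$ denotes continuous functions. As $\Gamma$ is finitely generated, the latter group is a subquotient of a finite sum of copies of $C(G,\Fp)$. So $X/pX$ is finitely generated, and hence so is $X$. The coordinates of the maps $P\mapsto\xi_P(\sigma)$, for $\sigma$ local, generate a submodule of $X$. Finitely many of them already generate it.
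\end{proof}

\begin{lemma}\label{manin}
Let $Q_1,\dots,Q_n$ be independent points of $E$ over a cover $Y$. Suppose that $|Q_i|\leq|p|^{3/2}$ on a non-empty open subset of $Y^\an$. Then the sections $\log Q_i$ on this set are linearly independent over $K$.
\end{lemma}

\begin{proof}
This is a form of Manin's theorem of the kernel \cite{Ma}. Applying the Picard--Fuchs operator to $\log Q_i$ gives a rational function $\mu(Q_i)$, by the same algebraic formula over $K$ and over $\mathbb C$. It suffices to show that these functions are independent over $\mathbb C$. If $\sum c_i\mu(Q_i)=0$, then the same combination of complex elliptic logarithms is a complex combination of the periods. Since $E$ is non-isotrivial, the two periods are independent over $\mathbb C$. So $\sum c_i[Q_i]=0$ in $H^1(Y^\circ(\mathbb C),\Lambda)\otimes\mathbb C$, where $\Lambda$ is the period lattice and $[Q_i]$ is the monodromy class of $\log Q_i$. A point with trivial monodromy class is infinitely divisible, hence zero. So the $[Q_i]$ are independent, and all $c_i$ vanish.
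\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $r$ be the Pr\"ufer rank of $\Gamma/\mathcal N$, and choose $e\geq1$ with $p^e>2r$. For $n$ large put $m=\lceil n/2\rceil$ and $j=n-m$. For $\chi\in\g^*-p\g^*$ we use Notation \ref{cyc} with
\[
Y=\C_m,\qquad\rho=p^{-m-c},\qquad a=\chi(a_m),\qquad M=M(a,j).
\]
Then $\beta=p^{-c}\|\chi(\Theta_m)\|$ and $\eta\ll p^{-n/4}$. Let $d_\chi$ be the dimension of $M\otimes\Q_p$ over $L=\Q_p(\zeta_{p^j})$. It is the multiplicity in $E(F_n)\otimes\mathbb C$ of the character of $G_m/G_n$ defined by $\chi$. Hence
\begin{equation}\label{count}
\rank E(F_n)-\rank E(F_{n-1})=p^{jd}\int_{\g^*-p\g^*}d_\chi\,d\chi,
\end{equation}
where $d\chi$ is the Haar probability measure on $\g^*$.

Let $P\in M$ with $\nu(P)\leq p^{-s}$. We claim that $pP$ satisfies the additional hypothesis of Proposition \ref{key}. Let $y'$ be fixed by $\mu_{p^{e+1}}$, with decomposition group $\Gamma'\subset\pi_1(Y_j^\circ)$. The set
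\[
\mathfrak b=\{\alpha\in\Z[\zeta_{p^{e+1}}]:\alpha P\in p^sE(\HH(y'))\}
\]
is an ideal containing $p^s$. Since $\nu$ is $G$-invariant, the Kummer map embeds $\Z[\zeta_{p^{e+1}}]/\mathfrak b$ in $H^1(\Gamma'/(\Gamma'\cap\mathcal N),E[p^s])$. Every subgroup of this group is generated by $2r$ elements. If $p\notin\mathfrak b$, then $\Z[\zeta_{p^{e+1}}]/\mathfrak b$ needs $p^e(p-1)>2r$ generators. So $p\in\mathfrak b$, as claimed.

Proposition \ref{key} now gives
\begin{equation}\label{two}
\sup_{\mathcal W}\|\log(p^4P)\|\leq\nu(P),\qquad|\xi_P(\sigma)|\leq\nu(P)/p.
\end{equation}
In the second inequality $\sigma\in\mathcal N$ lies in a decomposition group of a point of type 2 with $\beta\geq b\eta$. By continuity both inequalities hold for all $P\in M\otimes\Z_p$, where the logarithm is extended linearly.

Let $y_i\in\varprojlim\C_l^\an$ be the point attached to the decomposition group containing $\sigma_i$. Call a pair $(i,xG_m)$ \emph{bad} if $\beta(x^{-1}y_i)<b\eta$, and let $n_\chi$ be the number of bad pairs. We claim that $d_\chi\ll n_\chi$. If all pairs are bad, this is the trivial bound $d_\chi\ll[G:G_m]$, which comes from the embedding of the Mordell--Weil group in $H^1$ of a free group. Otherwise $\mathcal W$ is not empty. For one pair $(i,xG_m)$, the vanishing of $\xi_{xhP}(\sigma_i)$ for all $h\in G_m$ amounts to at most two $L$-linear conditions on $P$. So if $d_\chi>2n_\chi$, some non-torsion $P\in M\otimes\Z_p$ satisfies these conditions for all bad pairs. For the other pairs we apply \eqref{two} to the conjugates of $\sigma_i$. Lemma \ref{noeth} gives $\nu(P)\leq\nu(P)/p$, so $\nu(P)=0$. Then $\log(p^4P)=0$ on $\mathcal W$, contrary to Lemma \ref{manin}. This proves the claim.

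By the choice of $\iota$ and by equivariance, $\|\Theta_m(x^{-1}y_i)\|$ is bounded below independently of $x$, $i$ and large $m$. Fix a pair, and a coordinate of $\Theta_m(x^{-1}y_i)$ of maximal norm. When the other coordinates of $\chi$ are fixed, badness confines the corresponding coordinate of $\chi$ to a ball of radius $O(\eta)$. So the pair is bad for a set of $\chi$ of measure $O(\eta)$. Hence \eqref{count} is $O(p^{jd}[G:G_m]\eta)=O(p^{n(d-1/4)})$. Summing over $n$ proves the theorem, since $[F_n:F]\asymp p^{nd}$.
\end{proof}

\section{Rank bounds for large primes}

\begin{notn}
Let $k_0$ be a number field over which $\C$, the points of $S$, the curve $E$ with its level structure, and the $15$-torsion points of the Jacobian of $\C$ are defined. Choose $p_0\geq5$ so that the following hold for $p>p_0$.
\begin{enumerate}
\item[$(a)$] The prime $p$ is unramified in $k_0$, and $(\C,S)$ has good reduction above $p$.
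\item[$(b)$] The map $\C\to X(3)$ has degree less than $p-1$. It extends to a finite map of smooth models, and the preimage of the cusps lies in the closure of $S$.
\item[$(c)$] The image of $\Gamma$ in $\mathrm{SL}_2(\widehat\Z)$ maps onto $\mathrm{SL}_2(\Fp)$ and has no quotient $\Z/p$.
\end{enumerate}
Condition $(c)$ can be met because this image is open. It implies that in a Galois $p$-extension the torsion subgroup of $E$ does not grow, and has order prime to $p$. We shall enlarge $p_0$ once more in Proposition \ref{span}. For each $\iota$ let $x_\iota\in\C^\an$ be the Gauss point of the smooth model.
\end{notn}

\begin{lemma}\label{local}
Let $R$ be the ring of integers in a finite extension of $K_0(\zeta_p)$, with uniformiser $\pi$. Let $\mathcal A=R[[z]]$, and let $\mathcal B$ be the $\pi$-adic completion of $\mathcal A[1/z]$. Let $\mathcal G$ be $\mathbb G_m$, or an elliptic curve over $\mathcal A$ whose Hasse invariant $H\in\kappa[[z]]$ has order $h<p-1$. Then $V(\mathcal A[1/pz])=V(\mathcal B[1/p])$ for every $\mathcal G[p]$-torsor $V$ over $\mathcal A[1/pz]$.
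\end{lemma}

\begin{proof}
For $\mathbb G_m$ put $H=1$ and $h=0$. Let $\mathcal A'$ and $\mathcal B'$ be obtained by adjoining $t=z^{1/p}$, and let $\gamma$ send $t$ to $\zeta_pt$. Take $v\in V(\mathcal B[1/p])$. By Abhyankar's lemma $V$ extends over $\mathcal A'[1/p]$. Use $v$ to glue it to the trivial torsor over $\mathcal B'$. This gives a flat $\mathcal G[p]$-torsor on the punctured spectrum of $\mathcal A'$. Torsors under finite flat group schemes on a regular scheme extend uniquely across codimension two \cite[Lemme 2]{MB}, so we get a torsor over $\mathcal A'$.

As $\mathcal A'$ is strictly henselian, this torsor is a fibre of $p:\mathcal G\to\mathcal G$. So $v$ becomes a point $Q\in\mathcal G(\mathcal B')$ with $pQ\in\mathcal G(\mathcal A')$. The automorphism $\gamma$ acts on the torsor and fixes $v$, and two equivariant embeddings of the torsor in $\mathcal G$ differ by a translation. Hence $\gamma Q-Q\in\mathcal G(\mathcal A')$. It suffices to show that $Q\in\mathcal G(\mathcal A')$, because $\mathcal A'[1/pz]\cap\mathcal B[1/p]=\mathcal A[1/pz]$.

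Suppose not. The reduction of $Q$ lies in $\mathcal G(\kappa[[t]])$. By subtracting points of $\mathcal G(\mathcal A')$ successively, we may assume that $Q$ is in the formal group and that its parameter has leading term $\pi^iq$, where $q\in\kappa((t))$ has a pole, of order $n$ say. The leading coefficient of $pQ$ is $\alpha q+\alpha'Hq^p$ for constants $\alpha,\alpha'$ which are not both zero, and it must be regular. If $n\geq p$, then $Hq^p$ has a pole of order $p(n-h)>n$, which is impossible. So $0<n<p$. But then the leading term of $\gamma Q-Q$ is $(\zeta_p-1)\pi^i\,t\,dq/dt$, which has a pole. This is a contradiction.
\end{proof}

\begin{prop}\label{global}
Let $p>p_0$ and let $x=x_\iota$. The map $H^1(U_K,\Fp)\to H^1(\HH(x),\Fp)$ is injective. If $Y$ is a subcover of a Galois cover of $p$-power degree, then $Y^\an$ has only one point $y$ above $x$, and
\[
E(K(Y))\cap p^sE(\HH(y))=p^sE(K(Y))\qquad\text{for all }s.
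\]
\end{prop}

\begin{proof}
Let $V$ be a torsor over $U_K$ under $\mu_p$ or $E[p]$, with a point over $\HH(x)$. We show that this point comes from a section over $U_K$. Both descend to a finite extension of $K_0(\zeta_p)$, with ring of integers $R$. At each closed point of the special fibre, write the completed local ring as $\mathcal A=R[[z]]$, with $z=0$ on $S$ if $S$ passes through it. Our point gives an element of $V(\mathcal B[1/p])$.

This element is defined over $\mathcal A[1/pz]$. For $\mu_p$, and for $E[p]$ at points of good reduction, this is Lemma \ref{local}; the Hasse invariant has simple zeros on $X(3)$, so $h<p-1$ by $(b)$. At the other points $E$ is a Tate curve, so the monodromy group of $V$ over $\mathcal A[1/pz]$ is a $p$-group. By the case of $\mu_p$, the Galois group of $\mathcal B[1/p]$ maps onto its Frattini quotient, and hence onto the whole group. So the assertion holds there too. Away from $S$ the element is even defined over $\mathcal A[1/p]$, by normality. Thus each regular function on $V$ evaluates, up to a power of $p$, to a function on the formal completion of the smooth model with poles only along $S$. By formal GAGA it is algebraic, and we have our section.

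So for the modules $\Fp$ and $E[p]$, restriction from $U_K$ to $\HH(x)$ is bijective on $H^0$ and injective on $H^1$. The case of $\Fp$ shows that the decomposition group of $x$ maps onto every $p$-group quotient of $\Gamma$. Hence $y$ is unique. By the five lemma, the two properties pass to successive extensions of $E[p]$. The module induced from $E[p^s]$ on $Y^\circ$ is such an extension. Shapiro's lemma and Kummer theory finish the proof.
\end{proof}

\begin{lemma}\label{sen}
Consider a tower of finite \'etale Galois maps between open unit discs over $K$, whose group is an infinite $p$-adic Lie group. Then the tower does not split over any subdisc of its base.
\end{lemma}

\begin{proof}
Suppose that it splits over a disc of radius $\rho$, and choose compatible origins above the centre of this disc. For a finite \'etale map $\varphi$ of open discs $|\varphi'|$ is a constant $p^{-\delta(\varphi)}$, and $\delta$ is additive under composition. The maps to the base have $p^{\delta}\leq1/\rho$, by the Schwarz lemma for their local inverses. Let $I_0$ be a uniform open subgroup and put $I_m=I_0^{p^m}$. Let $D_m$ be the corresponding discs and $\delta_m=\delta(D_{m+1}\to D_m)$. Then $\sum\delta_m<\infty$.

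Let $\varphi:D'\to D$ be a step with abelian $p$-group $J$. For $\sigma\in J$ write $|\sigma(0)|=p^{-i(\sigma)}$. The function $\varphi$ is a unit times $\prod_\sigma(z-\sigma(0))$, so $\delta(\varphi)=\sum_{\sigma\neq1}i(\sigma)>0$. The disc of radius $p^{-t}$ has stabiliser $J_t=\{\sigma:i(\sigma)\geq t\}$. It maps onto the disc of radius $p^{-u}$, where $u=\sum_\sigma\min(t,i(\sigma))$, and $du/dt=|J_t|$. For a character $\chi$ of $J$, let $u(\chi)$ be the infimum of the $u\geq0$ such that its cyclic cover splits over radius $p^{-u}$. Then
\begin{equation}\label{cond}
\delta(\varphi)=\int_0^\infty\Big(1-\frac1{|J_t|}\Big)du=\frac1{|J|}\sum_\chi u(\chi).
\end{equation}

For $\sigma\neq1$ the function $\sigma(z)-z$ has no zeros, so $\sigma-1$ has norm $p^{-i(\sigma)}$ on $\mathcal O_K[[z]]$. Expand $\sigma^p-1$ in powers of $\sigma-1$. If $i(\sigma)>1/(p-1)$, we get $i(\sigma^p)=i(\sigma)+1$, and $\sigma$ has infinite order. So $i(\sigma)\leq1/(p-1)$, and the same expansion gives $i(\sigma^p)\geq p\,i(\sigma)$. Now let $\chi$ have order $p^l$ with $l\geq2$. Let $\sigma$ generate the group of its cyclic cover, and put $i_n=i(\sigma^{p^n})$ on that cover. Then
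\[
u(\chi)-u(\chi^p)=p(i_{l-1}-i_{l-2})\geq(p-1)p^{l-1}i_0\geq\tfrac12p^li_0=\tfrac12u(\chi^{p^{l-1}}).
\]
The resulting inequality is trivial when $\chi$ has smaller order. Average it over the characters of $I_m/I_{m+l}$, for $2\leq l\leq m+1$, and use \eqref{cond}. We find $\delta_n\geq\delta_m/2$ for $m\leq n\leq2m$. Hence $\delta_{2^i}\geq2^{-i}\delta_1$, and each block $2^i\leq n<2^{i+1}$ contributes at least $\delta_1/2$ to $\sum\delta_n$. This is a contradiction.
\end{proof}

\begin{prop}\label{span}
After enlarging $p_0$ the following holds for $p>p_0$. Let $G$ be a pro-$p$ quotient of $\Gamma$ with a uniform open normal subgroup $G_0$. Let $y_\iota\in\varprojlim\C_m^\an$ be the point above $x_\iota$. For every non-zero $\chi\in\g^*$ there is an $\iota$ with $\chi(\Theta_\iota(y_\iota))\neq0$.
\end{prop}

\begin{proof}
Suppose not. Since $G$ fixes each $y_\iota$, the $\chi$ which kill all the $\Theta_\iota(y_\iota)$ form a non-zero saturated $G$-stable submodule. Its annihilator is a proper saturated ideal $\mathfrak a\subset\g$. Replace $G$ by the infinite group $G/\exp(\mathfrak a)$. Then $\Theta_\iota(y_\iota)=0$ for all $\iota$. By Lemma \ref{zero}, for each $\iota$ the tower is $\rho$-split for some $\rho$.

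Let $I_\iota$ be the inertia group of $y_\iota$, which is normal in $G$. For each $m$, all but finitely many residue discs of $\C$ have as preimage in $\C_m$ a disjoint union of open discs, with stabiliser the image of $I_\iota$. As $\kappa$ is uncountable, some residue disc in $U^\an$ has this property for all $m$. By Lemma \ref{sen}, $I_\iota$ is finite. The quotient of $G$ by its largest finite normal subgroup is therefore an infinite pro-$p$ group in which all the $I_\iota$ die. Hence the space $V$ of classes in $H^1(U,\Fp)$ which are unramified at every $x_\iota$ is non-zero.

This space is stable under $\Gal(\overline\Q|k_0)$. The inertia groups at the places above $p$ act trivially on $V$. Indeed, by Proposition \ref{global}, $V$ embeds in $H^1$ of the residue field of $x_\iota$, on which $\Gal(\overline K_0|K_0)$ acts trivially. The other inertia groups act unipotently on $H^1(U,\Fp)$, because the points of $S$ are rational and the Jacobian is semistable by Raynaud's criterion. So $\det V$ is unramified at all finite places, and its order divides the narrow class number $h_0$ of $k_0$.

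Fix a place of $k_0$ at which $(\C,S)$ has good reduction, and take $p_0$ larger than its residue characteristic. The eigenvalues of its geometric Frobenius on $H^1(U)$ are algebraic integers of absolute value greater than one. For some non-empty product $\alpha$ of them, $p$ divides the norm of $\alpha^{h_0}-1\neq0$. This happens only for finitely many $p$, independent of $G$, and we take $p_0$ larger than all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $p>p_0$ and $r$. Each $p$-group $G$ of Pr\"ufer rank at most $r$ has a powerful normal subgroup $G_0$ whose index is bounded in terms of $p$ and $r$ \cite[Theorem 2.13]{DDMS}. For a cover with group $G$, let $n$ be the least integer such that $G_n$ acts trivially on $E(F')\otimes\Q$. By $(c)$, $G_n$ then acts trivially on $E(F')$. There are only finitely many covers of bounded degree, so it suffices to bound $n$.

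Suppose that $n\to\infty$ along a sequence of covers. After passing to a subsequence we may assume that for each $l$ the subcover $\C_l$ is eventually constant. The limiting covers form a tower whose group $G^\infty$ is infinite, pro-$p$ and of finite Pr\"ufer rank. Its subgroup $G_0^\infty$ is powerful, and $\C_l$ corresponds to $(G_0^\infty)^{p^l}$. After a shift of all indices $G_0^\infty$ is uniform \cite[Theorem 4.2]{DDMS}. Let $\g$ be its Lie lattice.

The set $\g^*-p\g^*$ is compact. So Proposition \ref{span} gives a finite set of embeddings and an $\varepsilon>0$ such that every $\psi\in\g^*-p\g^*$ satisfies
\begin{equation}\label{lower}
\|\psi(\Theta_\iota(y_\iota))\|\geq\varepsilon
\end{equation}
for one of them. Choose constants $b$ and $c$ as in Proposition \ref{key} and Lemma \ref{chain} which work for all these embeddings. The same $c$ works for every member of the sequence which agrees with the limiting tower up to $\C_{2j_0}$. Choose $j\geq j_0$ so large that
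\[
\lambda p^{c+1-j}<\varepsilon\qquad\text{and}\qquad b\lambda p^{(1-j)/2}\leq p^{-c}\varepsilon.
\]

Take a member of the sequence which agrees with the limiting tower up to $\C_{2j}$ and has $n\geq2j$. Put $m=n-j$. The group $G_m/G_n$ is abelian, and $G_{n-1}$ acts non-trivially on $E(F')\otimes\Q$. So there is a surjective character $\chi:G_m\to\Z/p^j$, with a lift $a$, such that $M=M(a,j)$ is infinite. The character $\chi_j$ is surjective, and it factors through $G_j/G_{2j}=\g/p^j\g$. Hence it comes from some $\psi\in\g^*-p\g^*$. Choose $\iota$ as in \eqref{lower}. Let $y$ be the point above $x_\iota$ on the cyclic cover $Y_j$ of $Y=\C_m$ defined by $\chi$.

By \eqref{compare}, and the estimate for $\Theta-\Theta_j$ in the limiting tower, we have $\|\Theta(\chi)(y)\|\geq\varepsilon$. With $\rho=p^{-m-c}$ and $e=1$ this says that $\beta(y)\geq b\eta$. Proposition \ref{key}$(iii)$, with $s=0$, gives $p^3M\subseteq p^8E(\HH(y))$. By Proposition \ref{global}, $p^3M\subseteq p^8E(K(Y_j))$. The group $E(K(Y_j))$ has no $p$-torsion, so $M=p^5M$. Since $M$ is finitely generated, it is finite. This contradiction proves the theorem.
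\end{proof}

\end{document}
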